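# Character rigidity and injectivity radius for arbitrary Euclidean buildings of higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove character rigidity and the Stuck–Zimmer theorem for every cocompact lattice on an irreducible Euclidean building of dimension at least two, including the exotic ones. Both follow from a noncommutative Nevo–Zimmer theorem whose proof uses no algebraic group. The same method shows that infinite free quotients of such buildings have unbounded injectivity radius, and that large finite ones have large injectivity radius at most points. These two statements are uniform over all buildings of bounded dimension and thickness.

## 1. Introduction

Throughout, a *building* X is a thick, locally finite, irreducible Euclidean building of dimension d ≥ 2. A *cocompact lattice* is a subgroup of Aut(X) acting properly and cocompactly. In dimension two there are *exotic* buildings, which do not come from algebraic groups.

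### Previous results

For higher rank lattices in algebraic groups, Margulis's normal subgroup theorem has been strengthened in two directions.

The first is ergodic and operator algebraic. It includes the theorems of Stuck–Zimmer [SZ] and Nevo–Zimmer [NZ], the character rigidity theorems of Bekka [Be2] and Peterson [Pe], and the noncommutative Nevo–Zimmer theorem of Boutonnet–Houdayer [BH]. Bader–Boutonnet–Houdayer [BBH] extended the last of these to all local fields.

The second is geometric. Benjamini–Schramm convergence of quotients was proved in [A+] for Lie groups and by Gelander–Levit [GL] over local fields. Frączyk–Gelander [FG] proved that infinite volume forces unbounded injectivity radius for higher rank simple Lie groups. Quantitative versions appear in [GMSY].

All these proofs use the ambient group. Exotic lattices are known to have property (T) [Op] and to be C\*-simple (Ciobotaru–Le Bars; see [LLV], which goes further). The normal subgroup theorem was proved by Bader–Furman–Lécureux [BFL] in type $\tilde A_2$ and by Lécureux–Witzel [LW] in all two-dimensional types. The introduction of [BFL] names the Stuck–Zimmer theorem and character rigidity as the next goals. To our knowledge, neither was known for any exotic lattice.

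### New results

A *character* is a conjugation-invariant positive definite function τ with τ(1) = 1. A subgroup is *confined* if its conjugates do not accumulate at the trivial subgroup.

**Theorem A.** *Let Γ be a cocompact lattice on a building.*

1. *Every extremal character of Γ is either δ₁ or the normalized trace of a finite-dimensional irreducible unitary representation.*
2. *Every ergodic measure-preserving action of Γ on a standard probability space is essentially free or concentrated on a finite orbit.*
3. *If a unitary representation π ≠ 0 has no nonzero finite-dimensional subrepresentation, then π weakly contains the regular representation, and $C^*_\pi(\Gamma)$ has a unique tracial state.*
4. *Every confined subgroup of Γ has finite index.*

In particular, the simple $\tilde C_2$-lattices of Titz Mite and Witzel (see [LW]) have exactly two extremal characters, 1 and δ₁.

Let Δ be the space of chambers at infinity with its harmonic measure class. Let Δ₁, …, Δ_d be the spaces of vertices at infinity of each type, so that $L^\infty(\Delta_i)\subset L^\infty(\Delta)$. We write *ucp* for unital completely positive.

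**Theorem B.** *Let a type-preserving cocompact lattice Γ act on a von Neumann algebra M. Let $E:M\to L^\infty(\Delta)$ be a normal equivariant ucp map with $E(M)\ne\mathbb C1$. Then there are i, a constant β > 0 and a normal equivariant \*-homomorphism $\theta:L^\infty(\Delta_i)\to M$ such that $E(\theta(h))=\beta h$ for all h.*

If $M^\Gamma=\mathbb C1$, then θ is unital and β = 1. This is the usual form of the noncommutative Nevo–Zimmer theorem.

The last theorem does not assume that X admits a lattice. Let Λ ≤ Aut(X) act freely on X. Call a chamber x, and its image in Λ\X, *R-thin* if some element of Λ∖{1} moves x by gallery distance at most R.

**Theorem C.** *For all d, q, R and ε > 0 there is N with the following property. Let X be any d-dimensional building whose panels lie in at most q+1 chambers. Let Λ ≤ Aut(X) act freely on X, and suppose that Y = Λ\X has more than N chambers, possibly infinitely many.*

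1. *Every chamber of Y is within gallery distance N of a chamber that is not R-thin.*
2. *If Y is finite, the proportion of R-thin chambers is less than ε.*

This applies, for example, to every connected simplicial 2-complex whose vertex links are incidence graphs of projective planes of order q.

### Method

The key idea of [LW], building on [BCL, BFL], is to replace the missing algebraic group by the singular Cartan flow with its prouniform measure, and to combine recurrence with martingale convergence. We use a one-sided version of this flow. Its martingales are harmonic sequences on chambers, and we allow them to be operator valued.

Averaging in a singular direction comes from [NZ], and finding the boundary in the centre of a subalgebra comes from [BH]. Those proofs use the Mautner phenomenon and a Gauss map to an algebraic variety. We replace these by Propositions 3.5 and 3.3, respectively. The use of stationary limits in Theorem C follows [FG].

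## 2. Geometry

We use standard facts on buildings [AB], with the complete apartment system and the CAT(0) metric.

### Charts

The model apartment Σ is a Euclidean vector space with affine Weyl group $W=T\rtimes W_0$, where T is the lattice of translations. Let C be the closed cone on which all simple roots are nonnegative. Fix $v_0\in T$ in the interior of C, and nonzero $v_1,\dots,v_d\in T$ on its extreme rays.

Let S be the set of panel types. Each s-panel lies in $q_s+1\ge3$ chambers, so each chamber has $q_s$ *s-neighbours*. For a function f on chambers, let $P_sf(x)$ be the mean of f over the s-neighbours of x. Then
$$P_s^2=q_s^{-1}+(1-q_s^{-1})P_s. \tag{1}$$
Moreover, $P_sf=f$ exactly when f is constant on the chambers of each s-panel.

A *chart* is a type-preserving isomorphism ι from Σ onto an apartment. For $u\in\Sigma\setminus\{0\}$, let $\iota[u]\in\partial X$ be the endpoint in direction u. Let $\iota[C]\in\Delta$ be the chamber at infinity of ι(C). For $c\in\Delta$ and $v\in C\setminus\{0\}$, put $c_v=\iota[v]$, where ι is any chart with $\iota[C]=c$. The set $\Delta_v=\{c_v:c\in\Delta\}$ is compact, and $\Delta_i=\Delta_{v_i}$.

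For chambers a of Σ and x of X, write $(a,x)\to c$ if some chart satisfies $\iota(a)=x$ and $\iota[C]=c$. Write $a\prec_s a'$ if a, a′ are s-neighbours and $v_0$ points to the a′-side of their common wall. Call this a *forward step*. We use the following standard facts. The first two describe the retraction centred at c.

- **(G1)** Given x and c, the chambers a with $(a,x)\to c$ form one T-orbit. Each set $O(a,x)=\{c:(a,x)\to c\}$ is nonempty, compact and open.
- **(G2)** Let $a\prec_s a'$. If $(a,x)\to c$, exactly one s-neighbour x′ of x satisfies $(a',x')\to c$. If $(a',x')\to c$, every s-neighbour x of x′ satisfies $(a,x)\to c$.
- **(G3)** Suppose $\iota[C]=\iota'[C]$. After precomposing ι with an element of T, the two charts agree on a translate of C. If they agree at a point o, they agree on o+C.
- **(G4)** An automorphism fixing ∂X pointwise is trivial.

For (G4), such an automorphism acts on every apartment by a translation. It also preserves every half-apartment, since by thickness each is an intersection of two apartments.

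### Tracks and harmonic sequences

Let $0\ne v\in T\cap C$ and let $a_0$ be any chamber of Σ. Choose a line with direction v through the interior of $a_0$ that misses all faces of codimension two. It crosses chambers $(a_n)_{n\in\mathbb Z}$ with
$$a_{n-1}\prec_{s_n}a_n,\qquad a_{n+p}=a_n+v$$
for some p ≥ 1. We call this gallery a *v-track*. Every type occurs among the $s_n$, because by irreducibility a gallery omitting a type stays in a finite residue.

Choose points $o_n$ on the line, interior to $a_n$, with $o_{n+p}=o_n+v$. For a chamber x of X, let $x(n)\in x$ correspond to $o_n$ under the type-preserving identification of $a_n$ with x.

A pair (n,x) *points to* $\xi\in\Delta_v$ if some chart has $\iota(a_n)=x$ and $\iota[v]=\xi$. Equivalently, the ray from x(n) to ξ starts in direction v. This is an open and closed condition on ξ. The ray then passes through the points $x_k(k)$, where $x_k=\iota(a_k)$ for k ≥ n. In particular, the *forward gallery* $(x_k)_{k\ge n}$ depends only on (n,x) and ξ.

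In an apartment containing x and c one sees that
$$(n,x)\text{ points to }c_v\iff (wa_n,x)\to c\ \text{ for some }w\in W_0\text{ fixing }v. \tag{2}$$
For such w, the gallery $(wa_n)$ is a v-track with the same types $s_n$.

The *predecessors* of (n,x) are the pairs (n−1,y) with y an $s_n$-neighbour of x. By (2) and (G2), if (n,x) points to ξ, then so do all its predecessors, and their forward galleries pass through x.

**Lemma 2.1.** *Fix $\xi\in\Delta_v$. Start at any pair and repeatedly move to a uniformly random predecessor. Almost surely one reaches a pair pointing to ξ.*

*Proof.* Choose c with $c_v=\xi$, and write $(k,x_k)$ for the walk. We choose $w_k\in W$ with $(w_ka_k,x_k)\to c$ recursively, using (G2).

If the step from $w_ka_{k-1}$ to $w_ka_k$ is forward, take $w_{k-1}=w_k$. Otherwise one predecessor allows $w_{k-1}=w_k$, and all the others satisfy $(w_ka_k,x_{k-1})\to c$. For these take $w_{k-1}=rw_k$, where r is the reflection in the wall between $w_ka_{k-1}$ and $w_ka_k$. Call this a *fold*. At a non-forward step it has probability at least 1/2.

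Let $u_k$ be the image of v under the linear part of $w_k$. At a fold, $u_k$ and $v_0$ point to opposite sides of the wall, so $\langle u_{k-1},v_0\rangle>\langle u_k,v_0\rangle$. Hence there are fewer than $|W_0|$ folds.

If $u_k\ne v$, then $\alpha(u_k)<0$ for some simple root α. The $w_k$-image of the track crosses a wall parallel to ker α in every p steps, and that step is not forward. So a fold occurs within p steps with probability at least 1/2. Almost surely, therefore, $u_k=v$ for some k, and then $(k,x_k)$ points to ξ. ∎

A *harmonic sequence* along the track is a bounded family of functions $f_n$ from the chambers of X to a Banach space such that
$$f_{n+p}=f_n,\qquad f_n=P_{s_n}f_{n-1}.$$
Let J(f) be the set of pairs (n,x) that have a predecessor (n−1,y) with $f_{n-1}(y)\ne f_n(x)$. For any set J of pairs, put
$$F(J)=\{\xi\in\Delta_v:\text{no pair in }J\text{ points to }\xi\}.$$
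This set is closed, and it is a proper subset of $\Delta_v$ when J is nonempty.

**Lemma 2.2.** *Let f be a harmonic sequence.*

1. *If J(f) is empty, then $f_n(x)$ is independent of n and x.*
2. *For every $\xi\in\Delta_v$, each value of f lies in the closed convex hull of its values at pairs pointing to ξ.*

*Proof.* (1) We have $f_{n-1}(y)=f_n(x)$ for any two distinct chambers of an $s_n$-panel. The panel has at least three chambers, so $f_{n-1}$ is constant on it and equals $f_n$ there. All types occur, so f is constant.

(2) Along the walk of Lemma 2.1, f is a bounded martingale. Stop it at the first pair pointing to ξ. ∎

### Schubert cells

The *c-cells* are the sets $D_u(c)=\{\iota[u]:\iota[C]=c\}$. Those with $u\in W_0v$ partition $\Delta_v$.

**Lemma 2.3.**

1. *If α is a simple root with reflection $r_\alpha$ and α(u) < 0, then $D_{r_\alpha u}(c)\subset\overline{D_u(c)}$.*
2. *Let $F\subset\Delta_v$ be closed, nonempty and proper, and suppose it is a union of c-cells for some c. Then F determines a vertex at infinity η(F) that belongs to every such c. This assignment commutes with type-preserving isomorphisms.*

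*Proof.* (1) We use the three half-apartments of [LW, §7.1]. Let $\iota[C]=c$. Let $H=\{\alpha=k\}$ be a wall, with sides $H^+=\{\alpha\ge k\}$ and $H^-=\{\alpha\le k\}$. By thickness, there is a third half-apartment L bounded by ι(H) that forms an apartment with each of $\iota(H^\pm)$.

Let $\iota_\pm$ be the chart onto $\iota(H^\pm)\cup L$ that agrees with ι on $H^\pm$. Then $\iota_+[C]=c$, so
$$\iota_-[r_\alpha u]=\iota_+[u]\in D_u(c).$$
As $k\to+\infty$, the half-spaces $H^-$ exhaust Σ, so these points converge to $\iota[r_\alpha u]$.

(2) Put $I=\{u\in W_0v:D_u(c)\subset F\}$ and $\sigma=\sum_{u\in I}u$. Let α be simple. By (1), if $u\in I$ and α(u) < 0, then $r_\alpha u\in I$. Hence α(σ) ≥ 0, with equality only if $r_\alpha I=I$. Since I is a nonempty proper subset of a $W_0$-orbit, we get $\sigma\in C\setminus\{0\}$.

For every chart with $\iota[C]=c$ we have $I=\{u\in W_0v:\iota[u]\in F\}$. So in any apartment A with c in its boundary, $c_\sigma$ is the direction of the sum of the unit vectors pointing to F∩∂A. Any two chambers at infinity lie in a common apartment, so $c_\sigma$ depends only on F. Let η(F) be the vertex of smallest type index in the simplex supporting $c_\sigma$. ∎

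## 3. Stationary systems

We need one framework for both a fixed building with a lattice and a random building.

Fix Σ and the parameters $q_s$. Consider a standard Borel space of *objects* b. Each consists of a building $X_b$ with enumerated chambers, a chamber at infinity $c_b$, and possibly further data. Fix also a groupoid of type-preserving isomorphisms $(X_b,c_b)\to(X_{b'},c_{b'})$. A function of pairs (b,x), where x is a chamber of $X_b$, is *invariant* if it is Borel and preserved by these isomorphisms. We use the same word for other Borel equivariant assignments. The operators $P_s$ act in the variable x.

A *stationary system* is a family of probability measures $\lambda_a$ on the invariant sets of pairs, indexed by the chambers a of Σ, such that:

- $\lambda_a$ depends only on the T-orbit of a;
- $(a,x)\to c_b$ holds $\lambda_a$-almost surely;
- for every bounded invariant h,
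$$\lambda_a(h)=\lambda_{a'}(P_sh)\qquad\text{whenever }a\prec_sa'. \tag{3}$$

By (3), all the $\lambda_a$ agree on invariant events that depend only on b. This gives a meaning to "almost every b". Fix a stationary system for the rest of this section.

The first lemma is the analogue of a standard fact on unimodular networks [AL].

**Lemma 3.1.** *If an invariant set N of pairs is null for every $\lambda_a$, then for almost every b no pair (b,x) lies in N.*

*Proof.* Let $a\prec_sa'$. By (3) and (1),
$$\lambda_{a'}(P_s1_N)=\lambda_a(1_N)=0,\qquad \lambda_a(P_s1_N)=\lambda_{a'}(P_s^21_N)=0.$$
So the set of neighbours of N is null for all the measures. Iterate. ∎

The next lemma is our form of recurrence.

**Lemma 3.2.** *Fix a v-track and bounded invariant real functions $h_n$ with $h_{n+p}=h_n$. Suppose that*
$$h_n(b,x)\le P_{s_n}h_{n-1}(b,x)$$
*whenever (n,x) points to $(c_b)_v$. Then for almost every b, equality holds at all such pairs.*

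*Proof.* Let $w\in W_0$ fix v. By (2) and (3),
$$\lambda_{wa_n}(h_n)\le\lambda_{wa_n}(P_{s_n}h_{n-1})=\lambda_{wa_{n-1}}(h_{n-1}).$$
A periodic monotone sequence is constant. Hence the set where $(wa_n,x)\to c_b$ and the inequality is strict is $\lambda_{wa_n}$-null. By (G1) it is null for every $\lambda_a$. Apply Lemma 3.1 and (2). ∎

**Proposition 3.3.** *Let $b\mapsto F_b\subset\Delta_v(X_b)$ be an invariant assignment of closed sets. For almost every b, the set $F_b$ is a union of $c_b$-cells.*

*Proof.* Fix $u\in W_0v$ and a $v_0$-track $(a_n)$. When $(a_n,x)\to c_b$, consider the compact set
$$U(n,x)=\{\iota[u]:\iota(a_n)=x,\ \iota[C]=c_b\}.$$
Put $h_n(b,x)=1$ if this set is defined and misses $F_b$, and $h_n(b,x)=0$ otherwise. For each predecessor we have $U(n-1,y)\subset U(n,x)$, so $h_n(b,x)\le h_{n-1}(b,y)$. By Lemma 3.2, for almost every b and every chart with $\iota[C]=c_b$, the number $h_n(b,\iota a_n)$ is independent of n.

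Suppose that $F_b$ meets $D_u(c_b)$, say at $\iota'[u]$ with $\iota'[C]=c_b$. Let ι be any chart with $\iota[C]=c_b$. By (G3) we may assume that $\iota a_n=\iota'a_n$ for large n. Then $h_n(b,\iota a_n)=0$ for large n, hence for all n.

So for each n there is a chart $\iota_n$ that agrees with ι on $o_n+C$ and has $\iota_n[u]\in F_b$. As $n\to-\infty$ these cones exhaust Σ. Since $F_b$ is closed, $\iota[u]\in F_b$. ∎

**Proposition 3.4.** *Let $0\ne v\in T\cap C$. Let $b\mapsto\Lambda_b\le\operatorname{Aut}(X_b)$ be an invariant assignment of groups that act properly and fix $(c_b)_v$. Then $\Lambda_b$ is trivial for almost every b.*

*Proof.* Fix a v-track. For $R\in\mathbb N$ put
$$h_n(b,x)=\#\{\gamma\in\Lambda_b:\operatorname{dist}(x(n),\gamma\cdot x(n))\le R\}^{-1}.$$
The displacement function of $\gamma\in\Lambda_b$ is convex and bounded on each ray to $(c_b)_v$, hence nonincreasing on it. So $h_n(b,x)\le h_{n-1}(b,y)$ for every predecessor of a pair pointing to $(c_b)_v$. By Lemma 3.2, for almost every b these are all equalities, for all R.

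Fix such a b, an element $\gamma\in\Lambda_b$, and a chart with $\iota[C]=c_b$. The finite sets of elements moving $\iota(o_n)$ by at most R are nested and have equal size, so they coincide. Thus γ has bounded displacement on the points $\iota(o_n)$, $n\in\mathbb Z$, and it fixes $\iota[-v]$. As ι was arbitrary, γ fixes $D_{-v}(c_b)$ pointwise. By repeated use of Lemma 2.3(1), it fixes $D_u(c_b)$ pointwise for every $u\in W_0(-v)$.

On an apartment with $c_b$ in its boundary, the displacement of γ is therefore nonincreasing in every direction of $W_0(-v)$. By irreducibility these vectors span Σ and sum to zero, so the displacement is constant on the apartment. The boundaries of these apartments cover $\partial X_b$. Hence γ = 1 by (G4). ∎

**Proposition 3.5.** *Fix a v-track. Suppose each b carries a harmonic sequence $f=f^b$ of self-adjoint contractions on a Hilbert space $H_b$, and a unit vector Ω cyclic for the unital algebra they generate. Suppose the moments*
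$$\langle f_{n_1}(x_1)\cdots f_{n_l}(x_l)\Omega,\Omega\rangle$$
*are invariant. Then $(c_b)_v\in F(J(f^b))$ for almost every b.*

*Proof.* Let $\mathcal R$ be the set of pairs pointing to $(c_b)_v$. Call two of them equivalent if their forward galleries satisfy $x_k=x'_k$ for some k, and hence for all larger k. A pair in $\mathcal R$ is equivalent to each of its predecessors.

For classes e, e′, let ℓ(e,e′) be the limit superior of the gallery distance from $x_k$ to $x'_k$. It is finite, because the two galleries follow asymptotic rays at the same speed.

Put $K=1+\sum_sq_s$. A gallery ball of radius r has at most $K^r$ chambers, and distinct classes occupy distinct chambers at each time k. So at most $K^r$ classes e′ satisfy $\ell(e,e')\le r$. The positive weights $\kappa(e,e')=(2K)^{-\ell(e,e')}$ therefore satisfy $\sum_{e'}\kappa(e,e')\le2$.

Let $H^0=\mathbb C\Omega$. Let $H^{l+1}$ be the closed span of the spaces $f_n(x)H^l$ with $(n,x)\in\mathcal R$. We prove the following by induction on l.

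> For almost every b and all $(n,x)\in\mathcal R$, the restriction of $f_n(x)$ to $H^l$ depends only on the class of (n,x).

Assume this for all smaller l. For classes $e_1,\dots,e_l$, the vector $f_{e_l}\cdots f_{e_1}\Omega$ is then well defined by choosing representatives. These vectors span a dense subspace of $H^l$. For each class e, define a Hilbertian seminorm on operators by
$$\|t\|_e^2=\sum_{e_1,\dots,e_l}\ \prod_{j=1}^l\kappa(e,e_j)\ \|t\,f_{e_l}\cdots f_{e_1}\Omega\|^2\le2^l\|t\|^2 .$$
It vanishes exactly when t vanishes on $H^l$.

Put $h_n(b,x)=\|f_n(x)\|_e^2$ if $(n,x)\in\mathcal R$ has class e, and $h_n(b,x)=0$ otherwise. These functions are bounded and invariant. They are p-periodic in n, since the shift $n\mapsto n+p$ preserves $\mathcal R$, ℓ and f.

All predecessors of $(n,x)\in\mathcal R$ lie in its class e, and $f_n(x)$ is the mean of their values. Hence
$$P_{s_n}h_{n-1}(b,x)-h_n(b,x)=\frac1{q_{s_n}}\sum_{y}\|f_{n-1}(y)-f_n(x)\|_e^2 ,$$
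where y runs over the $s_n$-neighbours of x. By Lemma 3.2 the right side vanishes on all of $\mathcal R$, for almost every b. This completes the induction.

The closed span of all the $H^l$ is invariant under $f_n(x)$ for $(n,x)\in\mathcal R$. By Lemma 2.2(2) it is invariant under all values of f, so it equals $H_b$. Therefore $\mathcal R\cap J(f)=\varnothing$. ∎

## 4. Proof of Theorem B

In this section Γ is a type-preserving cocompact lattice on X.

### The measures

Suppose a forward gallery leads from a to a′. It crosses no wall twice, so it is minimal. By (G2), the set O(a,x) is the disjoint union of the sets O(a′,x′), where x′ runs over the endpoints of galleries of that type from x. As a′ moves deep into C, these partitions refine each other evenly and separate points.

Giving equal mass to the pieces of each partition defines a probability measure $\nu_{a,x}$ on O(a,x). These are the prouniform measures of [LW, §6.3]. They are Γ-equivariant, depend only on the T-orbit of a, and satisfy
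$$\nu_{a,x}=\frac1{q_s}\sum_{x'}\nu_{a',x'}\qquad(a\prec_sa'), \tag{4}$$
where x′ runs over the s-neighbours of x. A convex combination ν of all of them, with positive coefficients, represents the harmonic measure class. By construction, a function $h\in L^\infty(\Delta)$ is determined by the numbers $\nu_{a,x}(h)$.

Write $\sum_x^\Gamma$ for the average over representatives of the Γ-orbits of chambers, with weights proportional to $1/|\Gamma_x|$. For a Γ-invariant function k on pairs of neighbours,
$$\textstyle\sum_x^\Gamma\sum_yk(x,y)=\sum_y^\Gamma\sum_xk(x,y). \tag{5}$$

Let $\mathcal J$ be a standard Borel Γ-space, and let $c\mapsto m_c\in\operatorname{Prob}(\mathcal J)$ be Borel and equivariant on an invariant conull set. Take the pairs $(c,J)\in\Delta\times\mathcal J$ as objects and the elements of Γ as isomorphisms. By (4) and (5), the formula
$$\lambda_a(h)={\textstyle\sum_x^\Gamma}\iint h(c,J,x)\,dm_c(J)\,d\nu_{a,x}(c) \tag{6}$$
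defines a stationary system. Here "almost every object" refers to $dm_c\,d\nu$.

**Lemma 4.1.** *Γ acts ergodically on Δ and essentially freely on each $\Delta_i$.*

*Proof.* For freeness, take $\mathcal J$ to be a point and apply Proposition 3.4 to the stabilizer of $c_{v_i}$ in Γ.

Let $h\in L^\infty(\Delta)^\Gamma$ and put $u_a(x)=\nu_{a,x}(h)$. By (4), $u_a=P_su_{a'}$ when $a\prec_sa'$. Give the Γ-invariant functions on chambers the norm $(\sum_x^\Gamma|u(x)|^2)^{1/2}$. Then $P_s$ is self-adjoint with spectrum in $\{1,-1/q_s\}$.

Along any track, the norms of $u_{a_n}$ are monotone and periodic, hence constant. So $u_{a_{n-1}}=P_{s_n}u_{a_n}=u_{a_n}$. All types occur, so each $u_a$ is constant. By (4) the constant is independent of a, and thus h is constant. ∎

Now let M and E be as in Theorem B. The support projection of E is Γ-invariant. Passing to the corresponding corner, we may assume that E is faithful.

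### Step 1: a nonconstant harmonic sequence

Let $\mathcal M$ be the von Neumann algebra of equivariant maps from the chambers of X to M. The operators $P_s$ are normal on $\mathcal M$. By (4) and (5), the normal states
$$\omega_a(g)={\textstyle\sum_x^\Gamma}\ \nu_{a,x}\big(E(g(x))\big)$$
satisfy $\omega_a=\omega_{a'}\circ P_s$ for $a\prec_sa'$.

Fix a v-track and put $Q=P_{s_p}\cdots P_{s_1}$. For $g\in\mathcal M$, let $f_0$ be a weak\* cluster point of $N^{-1}\sum_{k<N}Q^kg$. Then $Qf_0=f_0$, so $f_0$ extends to an equivariant harmonic sequence f. For each $w\in W_0$ fixing v, the state $\omega_{wa_0}$ is Q-invariant, so
$$\omega_{wa_0}(g)=\omega_{wa_0}(f_0). \tag{7}$$

Suppose that all these sequences are constant, for all tracks and all g. Then $P_sf_0=f_0$ for all s, so $\omega_a(f_0)$ is independent of a. Since $a_0$ was arbitrary, (7) gives $\omega_{wa}=\omega_a$ for every a and every $w\in W_0$ that fixes some $v_i$. As d ≥ 2, every simple reflection does so. These reflections and T generate W, so $\omega_a$ is independent of a.

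Each state $\nu_{a,x}\circ E$ is $\Gamma_x$-invariant. Testing on elements g supported on one orbit therefore shows that this state is independent of a. By (4) it is then independent of x. So E takes only scalar values, contrary to assumption.

Hence some track carries a nonconstant equivariant harmonic sequence f with values in M. Taking a real or imaginary part and rescaling, we may assume that its values are self-adjoint contractions.

### Step 2: central projections

Let A be the separable unital C\*-algebra generated by the values of f, and let $M_0$ be its weak closure. There is a Borel family of states $\phi_c$ on A with $E(t)(c)=\phi_c(t)$, equivariant on an invariant conull set.

Let $I_{n,x}$ be the closed two-sided ideal of A generated by the differences $f_{n-1}(y)-f_n(x)$, where (n−1,y) runs over the predecessors of (n,x). Its weak closure is $M_0z_{n,x}$ for a central projection $z_{n,x}$ of $M_0$. We have $\gamma z_{n,x}=z_{n,\gamma x}$. By Lemma 2.2(1), some $z_{n,x}$ is nonzero.

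Apply Proposition 3.5 to the GNS representations of the states $\phi_c$, using (6) with $\mathcal J$ a point. For almost every c, it shows that $\phi_c$ vanishes on $I_{n,x}$ whenever (n,x) points to $c_v$. Since E is normal,
$$E(z_{n,x})=0\quad\text{almost everywhere on }\{c:(n,x)\text{ points to }c_v\}. \tag{8}$$

### Step 3: the boundary factor

Let $\mathcal J$ be the compact space of all sets of pairs (n,x). The commuting projections $z_{n,x}$ have an equivariant joint spectral measure $\mathsf z$ on $\mathcal J$, with
$$\mathsf z\{J:(n,x)\in J\}=z_{n,x}.$$
Disintegrating $E\circ\mathsf z$ gives an equivariant family $m_c\in\operatorname{Prob}(\mathcal J)$. Since E is faithful, $\mathsf z$ has the same null sets as $m=\int m_c\,d\nu(c)$. In particular $m\{J\ne\varnothing\}>0$.

For almost every (c,J), the set F(J) contains $c_v$ by (8), and it is a union of c-cells by Proposition 3.3. If J is nonempty, Lemma 2.3(2) gives a vertex $\eta(J):=\eta(F(J))$ of c. By its construction this vertex is a Borel function of (c,J). It does not depend on c, so it is an m-measurable equivariant function of J.

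Choose i such that $\mathcal J_i=\{J\ne\varnothing:\eta(J)\in\Delta_i\}$ has positive measure. By Lemma 4.1, $m_c(\mathcal J_i)$ is almost everywhere equal to a constant β > 0. For bounded Borel h on $\Delta_i$, put
$$\theta(h)=\int_{\mathcal J_i}h(\eta(J))\,d\mathsf z(J).$$
Since $\eta(J)=c_{v_i}$ for almost every (c,J) with $J\in\mathcal J_i$, we get $E(\theta(h))=\beta h$. By faithfulness, θ vanishes on null functions. It is therefore a normal equivariant \*-homomorphism on $L^\infty(\Delta_i)$. ∎

## 5. Proof of Theorem A

**Proposition 5.1.** *Let a type-preserving cocompact lattice Γ act on a unital C\*-algebra A, and let $E:A\to L^\infty(\Delta)$ be an equivariant ucp map. There is a Γ-invariant positive functional ψ on A with the following property. If γ ≠ 1 and $t\in A$ satisfies $ty=\gamma(y)t$ for all $y\in A$, then $E(t)=\psi(t)1$.*

*Proof.* Extend E normally to $M=A^{**}$. Take a maximal family of homomorphisms $\theta_k$ as in the conclusion of Theorem B, with constants $\beta_k$, such that the invariant projections $e_k=\theta_k(1)$ are orthogonal. Put $e=1-\sum_k e_k$.

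By ergodicity, E(e) is a scalar. If it is nonzero, Theorem B applied to eMe and maximality show that E is scalar valued on eMe. If it is zero, E vanishes on eMe. In either case $\psi(y)1=E(eye)$ defines an invariant positive functional.

The relation $ty=\gamma(y)t$ extends to all $y\in M$, so t commutes with e and with each $e_k$. The image of $\theta_k$ lies in the multiplicative domain of the ucp map $\beta_k^{-1}E$ on $e_kMe_k$. From $te_k\theta_k(h)=\theta_k(\gamma h)te_k$ we get
$$E(te_k)\,(h-\gamma h)=0\qquad\text{for all }h\in L^\infty(\Delta_{i_k}).$$
By essential freeness, $E(te_k)=0$. Summing over k gives $E(t)=E(ete)$. ∎

Now let Γ be any cocompact lattice. Let Γ₀ be its type-preserving subgroup, which has finite index. We use three facts.

**(T)** The group Γ₀ has property (T) [Op]. Hence it has no invariant mean on a set whose orbits are all infinite. Also, if π has no nonzero finite-dimensional subrepresentation, then $B(H_\pi)$ has no state invariant under conjugation by π(Γ₀). Indeed, such a state gives almost invariant vectors in $\pi\otimes\bar\pi$ [Be1], and hence an invariant vector.

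**(Am)** The action of Γ₀ on Δ is topologically amenable [Lé]. That is, there are asymptotically equivariant continuous maps $\mu_k:\Delta\to\operatorname{Prob}(\Gamma_0)$. Consequently, for unital Γ₀-C\*-algebras $A'\subset A$, every equivariant ucp map $A'\to L^\infty(\Delta)$ extends equivariantly to A. To see this, take any ucp extension E′, using injectivity of $L^\infty(\Delta)$. Then take a point-weak\* cluster point of the maps
$$y\longmapsto\Big(c\mapsto\sum_\gamma\mu_k(c)(\gamma)\,E'(\gamma^{-1}y)(\gamma^{-1}c)\Big).$$

**(ICC)** Every nontrivial conjugacy class of Γ is infinite. Indeed, an element with finite class has bounded displacement by cocompactness, so it is trivial by (G4). By B. H. Neumann's lemma, any finite subset of Γ∖{1} can therefore be conjugated off any given finite set.

We also record an observation. If a positive definite function on Γ restricts to δ₁ on Γ₀, then it is square summable. This is Bessel's inequality, since its GNS vectors are orthonormal along each coset of Γ₀.

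*Proof of (3).* The restriction of π to Γ₀ also has no nonzero finite-dimensional subrepresentation. By Proposition 5.1 and (T), every Γ₀-equivariant ucp map $E:B(H_\pi)\to L^\infty(\Delta)$ satisfies
$$E(\pi(\gamma))=0\qquad(\gamma\in\Gamma_0\setminus\{1\}). \tag{9}$$
Such a map exists by (Am). The positive definite function $\gamma\mapsto\nu(E(\pi(\gamma)))$ on Γ is then square summable. By (ICC), its conjugates accumulate pointwise at δ₁. So δ₁ defines a tracial state on $C^*_\pi(\Gamma)$, and π weakly contains the regular representation.

Let τ be any tracial state on $C^*_\pi(\Gamma)$. View it as an equivariant map into $\mathbb C\subset L^\infty(\Delta)$, and extend it by (Am). By (9), τ∘π restricts to δ₁ on Γ₀. It is thus a square summable class function on Γ, so it equals δ₁ by (ICC).

*Proof of (1).* The GNS representation π of an extremal character generates a factor. If π has a nonzero finite-dimensional subrepresentation, this factor is a matrix algebra, and the character is its normalized trace. Otherwise the character is δ₁ by (3).

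*Proof of (2).* Let (Z,μ) be the action. If μ is not concentrated on a finite orbit, then almost every orbit is infinite. The representation $\pi=\int^\oplus\ell^2(\Gamma z)\,d\mu(z)$ then has no nonzero finite-dimensional subrepresentation. The vector $(\delta_z)_z$ defines the tracial state $\pi(\gamma)\mapsto\mu(\operatorname{Fix}\gamma)$. By (3) this is δ₁, so the action is essentially free.

*Proof of (4).* Let H ≤ Γ have infinite index. By (Am) there is a Γ₀-equivariant ucp map $E:\ell^\infty(\Gamma/H)\to L^\infty(\Delta)$. The indicator $t_\gamma$ of the fixed set of γ satisfies $t_\gamma y=\gamma(y)t_\gamma$. Proposition 5.1 and (T) give $E(t_\gamma)=0$ for $\gamma\in\Gamma_0\setminus\{1\}$.

So finitely many of these fixed sets cannot cover Γ/H. By compactness, some limit of conjugates of H meets Γ₀ trivially, and is therefore finite. By (ICC), the conjugates of this finite group accumulate at the trivial subgroup. Hence so do those of H. ∎

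## 6. Proof of Theorem C

A group acting freely on X is torsion-free, and its type-preserving subgroup has index at most (d+1)!. After replacing R by (d+1)!R, we may therefore assume that Λ preserves types. There are finitely many choices of Σ and of the $q_s$, so we fix them.

### A bounded certificate of infiniteness

The following functions form a "Ponzi scheme" in the sense of Block–Weinberger [BW].

**Lemma 6.1.** *There is L, depending only on Σ and the $q_s$, with the following property. If Y = Λ\X is infinite, there are Λ-invariant functions $g_s$ on chambers, with values in [−L,L], such that*
$$\sum_{s\in S}(g_s-P_sg_s)=1. \tag{10}$$

*Proof.* We first follow the spectral argument of [Op]. In ℓ² of the chambers of Y, let $U_s$ be the subspace of functions constant on s-panels. Since Y is infinite and connected, $\bigcap_sU_s=0$.

Rank two residues of X embed in Y. So $\cos\angle(U_s,U_t)$ is at most the second eigenvalue of the random walk on a generalized m-gon with parameters $q_s,q_t$. This eigenvalue is 0 for m = 2. For m = 3, 4, 6 its square is, by [FH],
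$$\frac{q_s+q_t+2\sqrt{q_sq_t}\cos(2\pi/m)}{(q_s+1)(q_t+1)}\le\frac89\cos^2\frac\pi m ,$$
where we use $q_s,q_t\ge2$, and $q_s=q_t$ when m = 3.

The cosine matrix of an affine Coxeter group is positive semidefinite. Hence the matrix with diagonal entries 1 and off-diagonal entries $-\cos\angle(U_s,U_t)$ has smallest eigenvalue at least $\epsilon_0=1-\sqrt{8/9}$. Under this hypothesis, Kassabov's theorem [Ka, Theorem 5.1] states that
$$\operatorname{dist}\Big(u,\bigcap_sU_s\Big)^2\le\epsilon_0^{-1}\sum_s\operatorname{dist}(u,U_s)^2 .$$

Applied to indicators of finite sets, this bounds the Cheeger constant of the chamber graph of Y from below. The coarea formula then bounds $\|u\|_1$ by a uniform multiple of $\sum_{x\sim y}|u(x)-u(y)|$. On each s-panel, $u-P_su$ is $(1+1/q_s)$ times the deviation of u from its mean. So for a uniform L,
$$\|u\|_1\le L\sum_s\|u-P_su\|_1\qquad(u\in\ell^1).$$

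The functional $(u-P_su)_s\mapsto\sum_xu(x)$ thus has norm at most L. Extend it to $\bigoplus_s\ell^1$ by Hahn–Banach. The extension is given by functions $g_s$ bounded by L. Since $P_s$ is symmetric, they satisfy (10). ∎

### Spaces of rooted quotients

Let $Z_0$ be the set of isomorphism classes of triples (X,Λ,x), with x a chamber. Two triples are close if large balls about the roots are isomorphic, respecting types and the Λ-orbit relation on chambers.

This space is compact and metrizable. Indeed, there are finitely many decorated balls of each radius. A local limit of buildings is a building, because each instance of the Weyl distance axioms is checked in a finite ball. By Arzelà–Ascoli, the limit relation is the orbit relation of the group of type-preserving automorphisms that preserve each class. This group acts freely, because distinct chambers sharing a vertex are inequivalent.

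Having an R-thin root is an open and closed condition. If the sizes of the quotients tend to infinity along a convergent sequence, then the limit quotient is infinite.

Define Z by adding functions $g=(g_s)$ as in Lemma 6.1, with pointwise convergence. Define $\hat Z$ by further adding $c\in\Delta$, with the relation $(a,y)\to c$ required to agree on large balls. Both spaces are compact and metrizable. For $\hat Z$, note that the rays to $c_{v_0}$ from the various chambers subconverge to pairwise asymptotic rays, and these determine the limit chamber.

The operators $P_s$ act on continuous functions on these spaces by moving the root, and dually on measures. We apply Section 3 to the objects (X,Λ,g,c) and all their isomorphisms. Invariant functions are then the Borel functions on $\hat Z$.

**Lemma 6.2.** *Let $\mathcal K\subset\operatorname{Prob}(Z)$ be nonempty, closed, convex and stable under all $P_s$. There is a stationary system on $\hat Z$ whose marginals on Z lie in $\mathcal K$.*

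*Proof.* Fix a chamber $a_*$ of Σ. Choose a probability measure μ on $\hat Z$, with marginal in $\mathcal K$, that is concentrated on the closed set where $(a_*,x)\to c$.

Given a, for every $t\in T$ sufficiently deep in C there is a forward gallery from a to $a_*+t$. If its type is $(s_1,\dots,s_l)$, put
$$\mu_{a,t}(h)=\mu(P_{s_l}\cdots P_{s_1}h).$$
This does not depend on the gallery: the word is reduced, so the operator is the average over a sphere for the Weyl distance.

By (G2), $\mu_{a,t}$ is concentrated where $(a,x)\to c$. Its marginal lies in $\mathcal K$. Moreover
$$\mu_{a,t}(h)=\mu_{a',t}(P_sh)\quad(a\prec_sa'),\qquad \mu_{a+t',\,t+t'}=\mu_{a,t}\quad(t'\in T).$$
Average over t in Følner sets of T that lie deeper and deeper in C. A diagonal weak limit is the required system. ∎

**Proposition 6.3.** *For every stationary system on $\hat Z$, the group Λ is almost surely trivial.*

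*Proof.* Suppose not. The event Λ ≠ 1 does not depend on the root, so conditioning on it gives another stationary system. We may thus assume Λ ≠ 1 almost surely. Apply Proposition 3.4 to the stabilizers in Λ of the d vertices of c. It shows that, almost surely, Λ fixes no vertex of c.

Let $m_a$ be the marginal of $\lambda_a$ on Z. Let m be the sum of the $m_a$ over the finitely many T-orbits of chambers. By Lemma 3.1, each $P_s$ is a well-defined normal operator on $L^\infty(Z,m)$.

Fix a v-track and a Borel function $h:Z\to[-1,1]$. As in Step 1 of Section 4, Cesàro averaging gives a harmonic sequence $(f_n)$ in $L^\infty(Z,m)$ with
$$m_{wa_0}(h)=m_{wa_0}(f_0)\qquad(w\in W_0,\ wv=v). \tag{11}$$
By Lemma 3.1, for almost every object the functions $x\mapsto f_n(X,\Lambda,g,x)$ form a harmonic sequence on all of X. This sequence is Λ-invariant, because Λ acts by automorphisms of (X,Λ,g).

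The Λ-invariant closed set F(J(f)) almost surely contains $c_v$, by Proposition 3.5 with $H_b=\mathbb C$. It is almost surely a union of c-cells, by Proposition 3.3. If it were proper, Λ would fix a vertex of c by Lemma 2.3(2). So J(f) is almost surely empty, and f is constant on X by Lemma 2.2(1).

Therefore $m_a(f_0)$ is independent of a, and (11) gives $m_{wa_0}=m_{a_0}$. Varying the track as in Section 4, we find that all the $m_a$ are equal. By (3), this common probability measure is invariant under every $P_s$. Integrating (10) at the root gives 0 = 1, a contradiction. ∎

### Conclusion

Suppose (1) fails for some R. Then there are rooted quotients with more than k chambers in which every chamber within distance k of the root is R-thin, for all k. A limit in $Z_0$ is an infinite quotient all of whose chambers are R-thin.

By Lemma 6.1, the set $Z'\subset Z$ where all chambers are R-thin is then nonempty. It is closed and stable under moving the root. Lemma 6.2 with $\mathcal K=\operatorname{Prob}(Z')$ gives a stationary system with Λ ≠ 1 almost surely. This contradicts Proposition 6.3.

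Suppose (2) fails for some R and ε. Take finite counterexamples whose sizes tend to infinity, and root each at a uniformly random chamber. The resulting measures on $Z_0$ are invariant under every $P_s$. A weak limit μ is also invariant. It is concentrated on infinite quotients and gives mass at least ε to R-thin roots.

Let $\mathcal K$ be the set of probability measures on Z that project to μ. It is nonempty by Lemma 6.1 and compactness. It is also closed, convex and stable under every $P_s$. By Lemma 6.2 and Proposition 6.3, Λ is μ-almost surely trivial. Then the root is almost surely not R-thin, a contradiction. ∎
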